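\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\ts{\otimes}
\newcommand\LL{\mathcal L}
\newcommand\KK{\mathcal K}
\newcommand\QQ{\mathcal Q}
\newcommand\GG{\mathcal G}
\newcommand\HH{\mathcal H}
\newcommand\id{\operatorname{id}}
\newcommand\ev{\operatorname{ev}}
\newcommand\Ad{\operatorname{Ad}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Tensor products of corona algebras and the K\"unneth formula]{Vanishing of $K$-theory for tensor products of corona algebras and the K\"unneth formula}
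\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimal tensor product of the Calkin algebra with itself has zero $K$-theory. The same is true for any two algebras chosen among coronas of stable $C^*$-algebras, ultraproducts of properly infinite $C^*$-algebras and Roe algebras modulo compact operators. We deduce that any two countable graded abelian groups are the $K$-theories of separable simple $C^*$-algebras with $KK$-contractible tensor product. We also show that a tensor product of MF algebras can be infinite, determine which von Neumann algebras satisfy the K\"unneth formula, and prove that the Roe algebra of a non-abelian free group does not. The main tool is a unilateral shift in the Fubini product of the compact operators with themselves.
\end{abstract}

\maketitle

\begin{flushleft}{\it Keywords: K\"unneth formula, Calkin algebra, Roe algebra, Kazhdan projection, MF algebra}

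\medskip

{\it 2020 Mathematics Subject Classification: 46L80, 46L06, 19K35}
\end{flushleft}

\tableofcontents

\section{Introduction}

The K\"unneth formula expresses the $K$-theory of a minimal tensor product $A\ts B$ in terms of the $K$-theories of $A$ and $B$. It is due to Atiyah \cite{at} for commutative algebras and to Schochet \cite{sc} for the bootstrap class. It has been derived from the Baum--Connes conjecture for many crossed products \cite{ceo,bd}. Oyono-Oyono and Yu \cite{oy} obtained it by cutting and pasting for a class that contains the uniform Roe algebras of spaces with bounded geometry and finite asymptotic dimension; see also \cite{wi}. Counterexamples are known as well. They come from six-term sequences that fail to be exact \cite{sk,hls,sp}, as explained in \cite[Remark 4.3]{ceo}.

Our purpose is to compute $K_*(A\ts B)$ for the quotient algebras in which index theory takes place. The answer does not depend on $K_*(A)$ and $K_*(B)$: it is always zero. For the Calkin algebra $\QQ$, which has $K_1(\QQ)=\Z$, we obtain
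$$K_0(\QQ\ts\QQ)=K_1(\QQ\ts\QQ)=0.$$
In particular, the external product of the class of the unilateral shift with itself vanishes. The general statement (Theorem \ref{thm-vanishing}) covers coronas of stable algebras, ultraproducts of properly infinite algebras and Roe algebras modulo compact operators. It also yields separable simple algebras with arbitrary countable $K$-theories and $KK$-contractible tensor product (Theorem \ref{thm-separable}).

The proof is an Eilenberg swindle that can be carried out in the tensor product although it is impossible in either factor. It takes place on a sequence of maximally entangled vectors of growing dimension. Property (T) places the projection onto their span in the minimal tensor product. Consecutive dimensions are chosen comparable, so that the shift along this sequence is there too. The same shift shows that the tensor square of $\prod M_n/\bigoplus M_n$ contains a non-unitary isometry, so the class of MF algebras is not closed under minimal tensor products (Theorem \ref{thm-MF}). The projection alone allows us to decide which von Neumann algebras satisfy the K\"unneth formula (Theorem \ref{thm-vN}), and gives a necessary condition for Roe algebras (Theorem \ref{thm-Roe}).

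The projection we use is a familiar one. Wassermann \cite{wa2} used finite dimensional representations of Kazhdan groups to produce non-exactness, and ideals like our Fubini ideal were studied by Wassermann \cite{wa1} and, with expanders, by Ozawa \cite{oz}. Bunke and Duenzinger \cite{bu} use a failure of the K\"unneth formula to show that the bootstrap class is not closed under countable products, and Lemma \ref{lem-rank} is an observation of the same kind. The description of the projection as a test for entanglement is that of \cite{ah}, and changing the amount of entanglement by small steps is an idea related to embezzlement \cite{dh}. Classes of infinite order that vanish in a reduced completion occur in the recent counterexamples \cite{o1,o2} to the injectivity of assembly maps. The preprint \cite{o3} obtains from quasitraces two simple stably finite algebras with properly infinite tensor product. We have not found the shift of Proposition \ref{prop-shift}, or the vanishing theorem, in earlier work.

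We do not settle the main open question of the subject, which is whether exact, or even nuclear, $C^*$-algebras satisfy the K\"unneth formula (see \cite{wi}). Our method needs both factors to be non-exact.

\medskip

Here is the plan. Section 2 recalls the K\"unneth formula and the Kazhdan projection. Section 3 constructs the shift and applies it to MF algebras. Section 4 introduces $C^*$-algebras of corona type and proves the vanishing theorem and its separable version. Section 5 deals with von Neumann algebras and Roe algebras.

\section{Overview of the K\"unneth formula and of Kazhdan projections}

This section fixes notation and collects the known results on which the proofs rely. The symbol $\ts$ between $C^*$-algebras always denotes the minimal tensor product. Homomorphisms are $*$-homomorphisms, and $M(A)$ is the multiplier algebra of $A$.

\subsection{The K\"unneth formula}

The external product defines a map
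$$\omega_{A,B}:K_*(A)\ts K_*(B)\longrightarrow K_*(A\ts B);\quad x\ts y\mapsto x\times y.$$

\begin{definition}
A $C^*$-algebra $A$ satisfies the {\bf K\"unneth formula} if, for every $C^*$-algebra $B$, the map $\omega_{A,B}$ fits in a natural exact sequence
$$0\to K_*(A)\ts K_*(B)\to K_*(A\ts B)\to \operatorname{Tor}(K_*(A),K_*(B))\to 0.$$
\end{definition}

In that case $\omega_{A,B}$ is injective and its cokernel is a torsion group. The formula holds for matrix algebras over commutative $C^*$-algebras and for their finite direct sums \cite{sc,ceo}.

We use three standard facts.
\begin{enumerate}
\item If $v$ is an isometry in $M(A)$, then $\Ad v:a\mapsto vav^*$ induces the identity of $K_*(A)$. For separable $A$ it represents the unit of $KK(A,A)$.
\item The tensor product of two completely bounded maps is bounded on the minimal tensor product.
\item Let $\theta:E\to F$ be a completely positive contraction whose restriction to a $C^*$-subalgebra $I$ is multiplicative. Then $\theta(xy)=\theta(x)\theta(y)$ for all $x$ in $E$ and $y$ in $I$ \cite[Proposition 1.5.7]{bo}.
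\end{enumerate}

\subsection{A Kazhdan projection in a minimal tensor product}\label{subsec-kazhdan}

The group $\Gamma=SL_3(\Z)$ has property (T) \cite{bhv}. Hence $C^*_{\max}(\Gamma)$ contains a projection, the Kazhdan projection, which acts in every unitary representation as the orthogonal projection onto the invariant vectors \cite{aw}.

Let $\ell_n$ be the $n$-th prime. The group $\Gamma$ maps onto $SL_3(\Z/\ell_n\Z)$, and thus acts $2$-transitively on the projective plane over $\Z/\ell_n\Z$. Let $V_n$ be the space of functions with sum zero on this plane. It carries an irreducible unitary representation $\pi_n$ of dimension $d_n=\ell_n^2+\ell_n$. By Bertrand's postulate,
\begin{equation}\label{eq-dim}
d_n<d_{n+1}\leqslant 4d_n.
\end{equation}
Choose an orthonormal basis $\xi_{n,1},\ldots,\xi_{n,d_n}$ of $V_n$ consisting of real-valued functions, and set
$$\Omega_n=d_n^{-1/2}\sum_{i=1}^{d_n}\xi_{n,i}\ts\xi_{n,i}.$$
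Let $p_n$ be the orthogonal projection onto $\C\Omega_n$.

Throughout the paper, $V=\bigoplus_{n\geqslant1}V_n$. We write $\LL$ for the algebra of bounded operators on $V$, $\KK$ for the compact operators and $\QQ=\LL/\KK$ for the Calkin algebra. We also set
$$\mathcal B=\prod_n\LL(V_n)\subseteq\LL.$$
Fix a system of matrix units $(e_{ij})_{i,j\geqslant1}$ for $\KK$ and put $P_k=e_{11}+\cdots+e_{kk}$.

\begin{lemma}\label{lem-p}
The strong sum $p=\sum_np_n$ belongs to $\mathcal B\ts\mathcal B$.
\end{lemma}

\begin{proof}
Let $\pi=\bigoplus\pi_n$. The representation $\gamma\mapsto\pi(\gamma)\ts\pi(\gamma)$ defines a homomorphism $C^*_{\max}(\Gamma)\to\mathcal B\ts\mathcal B$. The image of the Kazhdan projection is the projection onto the invariant vectors of $V\ts V$.

The matrices of the $\pi_n$ are real orthogonal in the chosen bases. Hence the invariant vectors of $V_n\ts V_m$ correspond to the intertwiners from $\pi_m$ to $\pi_n$. By Schur's lemma and (\ref{eq-dim}), there are none if $n\neq m$, and they form the line $\C\Omega_n$ if $n=m$.
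\end{proof}

\section{The Fubini ideal}

We now introduce an ideal of $\LL\ts\LL$ in which rank one projections have zero $K$-theory class. We then show that this ideal maps to many tensor products.

\subsection{A shift in the Fubini ideal}

\begin{definition}
The {\bf Fubini ideal} $\GG$ is the intersection of the kernels of the two quotient maps $\LL\ts\LL\to\QQ\ts\LL$ and $\LL\ts\LL\to\LL\ts\QQ$.
\end{definition}

It contains $\KK\ts\KK$, which is the algebra of compact operators on $V\ts V$.

\begin{lemma}\label{lem-ghost}
Let $\psi$ and $\psi'$ be completely bounded maps from $\LL$ to $C^*$-algebras. If one of them vanishes on $\KK$, then $\psi\ts\psi'$ vanishes on $\GG$.
\end{lemma}

\begin{proof}
Suppose that $\psi$ vanishes on $\KK$. Since $M_k(\QQ)=M_k(\LL)/M_k(\KK)$ for all $k$, the induced map on $\QQ$ is completely bounded. Hence $\psi\ts\psi'$ factors through $\QQ\ts\LL$. The other case is symmetric.
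\end{proof}

\begin{proposition}\label{prop-shift}
The projection $p$ belongs to $\GG$, and there is an element $W$ of $\GG$ such that
$$W^*W=p\quad\text{and}\quad WW^*=p-p_1.$$
\end{proposition}

\begin{proof}
For $\xi$ in $V_n$ and $\eta$ in $V_m$, let $\phi_{\xi,\eta}$ be the corresponding vector functional on $\LL$. The slice $(\id\ts\phi_{\xi,\eta})(p)$ is zero if $n\ne m$, and is supported on $V_n$ if $n=m$. In both cases it has finite rank. So all these slices of the image of $p$ in $\QQ\ts\LL$ vanish. The subspaces $V_n$ span a dense subspace of $V$ and the tensor product is spatial, so this image is zero. By symmetry $p$ lies in $\GG$.

Let $J$ be the isometry of $V$ defined by $J\xi_{n,i}=\xi_{n+1,i}$, and set
$$T=p\,(J\ts J)\,p.$$
This is an element of $p\GG p$. The vector $(J\ts J)\Omega_n$ lies in $V_{n+1}\ts V_{n+1}$, and its inner product with $\Omega_{n+1}$ is $d_n/\sqrt{d_nd_{n+1}}$. Therefore
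$$T\Omega_n=\sqrt{d_n/d_{n+1}}\;\Omega_{n+1}.$$
By (\ref{eq-dim}) we have $T^*T\geqslant p/4$, so $T^*T$ is invertible in the unital $C^*$-algebra $p\GG p$. The element $W=T(T^*T)^{-1/2}$ of $p\GG p$ sends $\Omega_n$ to $\Omega_{n+1}$ for every $n$, which gives the result.
\end{proof}

Let $\GG_0$ be the separable $C^*$-subalgebra of $\GG$ generated by $W$ and $\KK\ts\KK$, and let $e=e_{11}\ts e_{11}$.

\begin{corollary}\label{cor-zero}
The class $[e]$ vanishes in $K_0(\GG_0)$.
\end{corollary}

\begin{proof}
The rank one projections $e$ and $p_1$ are equivalent in $\KK\ts\KK$, and $[p_1]=[W^*W]-[WW^*]=0$.
\end{proof}

\subsection{Extendible homomorphisms}

\begin{definition}\label{def-extendible}
Let $A$ and $A'$ be $C^*$-algebras. A homomorphism $\iota:A\ts\KK\to A'$ is {\bf extendible} if there exist
\begin{itemize}
\item a $C^*$-algebra $E$ with a surjective homomorphism $q:E\to A$;
\item a completely positive contraction $\theta:E\ts\LL\to A'$,
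\end{itemize}
such that the restriction of $\theta$ to $E\ts\KK$ is $\iota\circ(q\ts\id)$.
\end{definition}

The map $\theta$ is not assumed to be multiplicative, nor to factor through $A\ts\LL$. The next proposition shows that both defects disappear on the Fubini ideal. We reorder tensor factors without comment.

\begin{proposition}\label{prop-extension}
Let $\iota:A\ts\KK\to A'$ and $\iota':B\ts\KK\to B'$ be extendible homomorphisms. Then $\iota\ts\iota'$ extends from $A\ts B\ts\KK\ts\KK$ to a homomorphism
$$\Phi:A\ts B\ts\GG\longrightarrow A'\ts B'.$$
\end{proposition}

\begin{proof}
Let $(E,q,\theta)$ and $(E',q',\theta')$ be as in Definition \ref{def-extendible}. Represent $A'$ and $B'$ faithfully on Hilbert spaces $\HH$ and $\HH'$, so that $A'\ts B'$ acts faithfully on $\HH\ts\HH'$.

\smallskip
{\bf Step 1: decomposition of $\theta$.} Let $\HH_0$ be the closed span of $\iota(A\ts\KK)\HH$, and let $\HH_1$ be its orthogonal complement. Since $A\ts\KK$ is an ideal of $A\ts\LL$, its non-degenerate representation $\iota$ on $\HH_0$ extends to a representation $\tilde\iota$ of $A\ts\LL$ on $\HH_0$.

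The restriction of $\theta$ to the ideal $E\ts\KK$ is multiplicative. Hence, for $x$ in $E\ts\LL$ and $y$ in $E\ts\KK$,
$$\theta(x)\theta(y)=\theta(xy)=\iota\big((q\ts\id)(xy)\big).$$
It follows that $\theta(x)$ leaves $\HH_0$ invariant and acts there as $\tilde\iota((q\ts\id)(x))$. The range of $\theta$ is self-adjoint, so $\HH_1$ is invariant too. Thus
$$\theta=\theta_0\oplus\theta_1,\qquad\theta_0=\tilde\iota\circ(q\ts\id),$$
where $\theta_1$ is completely positive and vanishes on $E\ts\KK$. In the same way, $\theta'=\theta'_0\oplus\theta'_1$ on $\HH'_0\oplus\HH'_1$, with $\theta'_0=\tilde\iota'\circ(q'\ts\id)$.

\smallskip
{\bf Step 2: construction of $\Phi$.} The map $\tilde\iota\ts\tilde\iota'$ is a representation of $A\ts B\ts\LL\ts\LL$ on $\HH_0\ts\HH'_0$. Let $\Phi$ be its restriction to $A\ts B\ts\GG$, extended by zero on the orthogonal complement of $\HH_0\ts\HH_0'$. This is a homomorphism into the bounded operators on $\HH\ts\HH'$, and it extends $\iota\ts\iota'$. It remains to show that its range lies in $A'\ts B'$.

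Let $a$ be in $E$, $b$ in $E'$ and $g$ in $\GG$. The element $(\theta\ts\theta')(a\ts b\ts g)$ belongs to $A'\ts B'$. It is the direct sum of the four operators
$$\big(\theta_i(a\ts\bullet)\ts\theta'_k(b\ts\bullet)\big)(g),\qquad i,k\in\{0,1\}.$$
The maps $\theta_i(a\ts\bullet)$ and $\theta'_k(b\ts\bullet)$ are completely bounded on $\LL$, and those with index $1$ vanish on $\KK$. By Lemma \ref{lem-ghost}, only the term $i=k=0$ remains. Therefore
$$\Phi(q(a)\ts q'(b)\ts g)=(\theta\ts\theta')(a\ts b\ts g)\in A'\ts B'.$$
The elements $q(a)\ts q'(b)\ts g$ span a dense subspace of $A\ts B\ts\GG$, and the proposition follows.
\end{proof}

\subsection{Tensor products of MF algebras}

Let $\mathcal M=\prod_kM_k(\C)/\bigoplus_kM_k(\C)$. Every isometry in $\mathcal M$ is unitary. The separable $C^*$-subalgebras of $\mathcal M$ are MF algebras, and MF algebras are stably finite \cite{bk}.

\begin{theorem}\label{thm-MF}
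The algebra $\mathcal M\ts\mathcal M$ contains a non-unitary isometry. Consequently, there is a separable unital MF algebra $A$ such that $A\ts A$ is infinite, and in particular not MF.
\end{theorem}

\begin{proof}
Identify $P_k\LL P_k$ with $M_k(\C)$. Define a completely positive contraction $\theta:\LL\to\mathcal M$ by sending $T$ to the class of $(P_kTP_k)_k$. For compact $T$ we have $\|P_kTP_k-T\|\to0$, so the restriction $\iota$ of $\theta$ to $\KK$ is an injective homomorphism. It is extendible, with $E=\C$.

Proposition \ref{prop-extension} provides a homomorphism $\Phi:\GG\to\mathcal M\ts\mathcal M$ that extends the injective homomorphism $\iota\ts\iota$. The element $S=\Phi(W)+1-\Phi(p)$ satisfies
$$S^*S=1\quad\text{and}\quad SS^*=1-\Phi(p_1)\neq1.$$
Finally, $S$ belongs to $A\ts A$ for some separable unital $C^*$-subalgebra $A$ of $\mathcal M$.
\end{proof}

\section{$C^*$-algebras of corona type and the vanishing theorem}

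This section contains the main result. We first describe the class of algebras to which it applies.

\subsection{$C^*$-algebras of corona type}

\begin{definition}
A $C^*$-algebra $A$ is {\bf of corona type} if there exist an extendible homomorphism $\iota:A\ts\KK\to A$ and an isometry $v$ in $M(A)$ such that $\iota(a\ts e_{11})=vav^*$ for all $a$ in $A$.
\end{definition}

In each of the following examples $A$ is a quotient $E/I$. We give a map $\theta$ that has, on $E\ts\KK$, the form
\begin{equation}\label{eq-theta}
\theta(a\ts e_{ij})=s_i\,q(a)\,s_j^*,
\end{equation}
where $s_1,s_2,\ldots$ are isometries in $M(A)$ with orthogonal ranges. This is enough: the formula $\iota(a\ts e_{ij})=s_ias_j^*$ defines a homomorphism on $A\ts\KK$, and we can take $v=s_1$.

\begin{example}\label{ex-corona}
Let $D$ be a stable $C^*$-algebra and let $A=M(D)/D$. Fix an isomorphism $D\ts\KK\cong D$ implemented by isometries $t_1,t_2,\ldots$ of $M(D)$ with $\sum t_it_i^*=1$ strictly, so that $d\ts e_{ij}$ corresponds to $t_idt_j^*$. Let $\theta$ be the composition of the homomorphisms
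$$M(D)\ts\LL\longrightarrow M(D\ts\KK)\cong M(D)\longrightarrow A.$$
Then (\ref{eq-theta}) holds with $s_i=q(t_i)$, so $A$ is of corona type. For $D=\KK$ we get the Calkin algebra.
\end{example}

\begin{example}\label{ex-ultra}
Let $(D_k)_{k\geqslant1}$ be $C^*$-algebras such that each $M(D_k)$ contains isometries $t_{k,1},t_{k,2},\ldots$ with orthogonal ranges. For instance, $D_k$ may be stable, or unital and properly infinite. Let $E=\prod_kD_k$, and let $A$ be either $E/\bigoplus_kD_k$ or the ultraproduct along a free ultrafilter. For $T$ in $\LL$ with matrix $(T_{ij})$, set
$$\theta\big((a_k)_k\ts T\big)=q\Big(\Big(\sum_{i,j\leqslant k}T_{ij}\,t_{k,i}\,a_k\,t_{k,j}^*\Big)_k\Big).$$
The $k$-th coordinate is a completely positive contraction $E\ts\LL\to M_k(D_k)$ followed by a homomorphism $M_k(D_k)\to D_k$. Hence $\theta$ is a completely positive contraction. It satisfies (\ref{eq-theta}), with $s_i$ the multiplier given by $(t_{k,i})_k$. So $A$ is of corona type.
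\end{example}

\begin{example}\label{ex-Roe}
Let $\Sigma$ be an infinite metric space whose balls are finite, and let $H$ be a separable infinite dimensional Hilbert space. The Roe algebra $C^*(\Sigma)$ is the norm closure of the operators on $\ell^2(\Sigma)\ts H$ that have finite propagation and compact matrix entries. It contains the compact operators as an ideal, and we denote the quotient by $C^*_\infty(\Sigma)$.

Fix a point $x_0$ of $\Sigma$, and use a unitary $H\ts V\cong H$ to let $C^*(\Sigma)\ts\LL$ act on $\ell^2(\Sigma)\ts H$. Let $\chi$ be the projection of propagation zero that acts over the point $x$ as $1_H\ts P_{k(x)}$, where $k(x)$ is the least integer larger than $d(x,x_0)$. If $a$ has finite propagation and compact entries, then so does $\chi(a\ts T)\chi$ for every $T$ in $\LL$. Hence
$$\theta(a\ts T)=q\big(\chi(a\ts T)\chi\big)$$
defines a completely positive contraction $C^*(\Sigma)\ts\LL\to C^*_\infty(\Sigma)$.

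The operator $(1-\chi)(1\ts e_{ii})$ is supported over a finite subset of $\Sigma$. So $\chi(a\ts e_{ij})\chi-a\ts e_{ij}$ is compact for all $a$ in $C^*(\Sigma)$. This gives (\ref{eq-theta}), with $s_i$ induced by the inclusion of $H$ as $H\ts e_{ii}V$. Thus $C^*_\infty(\Sigma)$ is of corona type.
\end{example}

\subsection{The vanishing theorem}

\begin{theorem}\label{thm-vanishing}
Let $A$ and $B$ be $C^*$-algebras of corona type. Then
$$K_*(A\ts B\ts C)=0$$
for every $C^*$-algebra $C$. In particular, $K_*(A\ts B)=0$.
\end{theorem}

\begin{proof}
Let $(\iota,v)$ and $(\iota',v')$ be the data for $A$ and $B$, and let $\Phi:A\ts B\ts\GG\to A\ts B$ be given by Proposition \ref{prop-extension}. Consider the homomorphism
$$\alpha:A\ts B\longrightarrow A\ts B\ts\GG_0;\quad x\mapsto x\ts e.$$
Since $\Phi$ extends $\iota\ts\iota'$, we have
\begin{equation}\label{eq-factor}
\Phi\circ\alpha=\Ad(v\ts v').
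\end{equation}
Hence $(\Phi\ts\id_C)\circ(\alpha\ts\id_C)$ induces the identity of $K_*(A\ts B\ts C)$. On the other hand, $\alpha\ts\id_C$ induces the external product with the class $[e]$ of $K_0(\GG_0)$. This class is zero by Corollary \ref{cor-zero}. So the identity of $K_*(A\ts B\ts C)$ is the zero map.
\end{proof}

\begin{corollary}\label{cor-Calkin}
The tensor square $\QQ\ts\QQ$ of the Calkin algebra has zero $K$-theory. No $C^*$-algebra of corona type with non-zero $K$-theory satisfies the K\"unneth formula.
\end{corollary}

\begin{proof}
The first assertion follows from Example \ref{ex-corona}. If $A$ is of corona type, then $\omega_{A,\QQ}$ is the zero map. Its domain is $K_*(A)$, up to a shift of degree, because $K_0(\QQ)=0$ and $K_1(\QQ)=\Z$. So it is not injective unless $K_*(A)=0$.
\end{proof}

\begin{example}\
\begin{enumerate}
\item For a stable algebra $D$ we have $K_*(M(D)/D)\cong K_{*+1}(D)$. So the corona of $D$ fails the K\"unneth formula as soon as $K_*(D)\ne0$.
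\item Let $\Sigma$ be the vertex set of an infinite connected locally finite graph. The shift along a ray, tensored with a rank one projection of $H$, shows that rank one projections have zero class in $K_0(C^*(\Sigma))$. Hence $K_1(C^*_\infty(\Sigma))\neq0$, and $C^*_\infty(\Sigma)$ fails the K\"unneth formula.
\end{enumerate}
\end{example}

\begin{remark}
The maximal tensor product behaves as expected. It is exact, and $K_*(\LL\ts_{\max}\QQ)=0$ by the usual Eilenberg swindle in $\LL$. Hence $K_0(\QQ\ts_{\max}\QQ)\cong K_1(\KK\ts\QQ)=\Z$. The same argument gives $K_*(\QQ\ts B)\cong K_{*+1}(B)$ for every exact $C^*$-algebra $B$. This is why Theorem \ref{thm-vanishing} says nothing about exact algebras.
\end{remark}

\subsection{Separable examples}

The vanishing is not an effect of non-separability.

\begin{theorem}\label{thm-separable}
Let $G$ and $G'$ be countable $\Z/2\Z$-graded abelian groups. There exist separable, unital, simple and purely infinite $C^*$-algebras $A$ and $B$ such that
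\begin{itemize}
\item $K_*(A)\cong G$ and $K_*(B)\cong G'$;
\item $A\ts B$ is $KK$-contractible.
\end{itemize}
\end{theorem}

\begin{proof}
There are stable Kirchberg algebras $D$ and $D'$ with $K_{*+1}(D)\cong G$ and $K_{*+1}(D')\cong G'$ \cite[Proposition 4.3.3]{ro2}. Let $\mathsf A$ and $\mathsf B$ be their coronas. They are unital, simple and purely infinite \cite{ro1,li}, and their $K$-theories are $G$ and $G'$. Let $v$, $v'$ and $\Phi$ be as in the proof of Theorem \ref{thm-vanishing}, using the data of Example \ref{ex-corona}. The isometries $v$ and $v'$ are not unitary.

We choose by induction increasing sequences of separable unital $C^*$-subalgebras $A_n\subseteq\mathsf A$ and $B_n\subseteq\mathsf B$. We require that
\begin{enumerate}
\item $\Phi(A_n\ts B_n\ts\GG_0)\subseteq A_{n+1}\ts B_{n+1}$;
\item $v$ lies in $A_1$ and $K_*(A_1)\to K_*(\mathsf A)$ is onto;
\item the kernel of $K_*(A_n)\to K_*(\mathsf A)$ maps to zero in $K_*(A_{n+1})$;
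\item for every $a$ in a countable dense set of positive norm one elements of $A_n$, there is $x$ in $A_{n+1}$ with $x^*ax=1$ and $\|x\|\leqslant2$,
\end{enumerate}
and that the analogues of (2), (3) and (4) hold for the $B_n$. Each condition only asks for countably many new elements. For (1), note that every element of $\mathsf A\ts\mathsf B$ lies in a tensor product of separable subalgebras. For (2) and (3), the groups involved are countable and $K$-theory commutes with inductive limits. For (4), the elements $x$ exist in $\mathsf A$ because it is simple and purely infinite.

Let $A$ and $B$ be the closures of $\bigcup A_n$ and $\bigcup B_n$. By (2) and (3), their $K$-theories are $G$ and $G'$. By (4) and approximation, for every non-zero positive $a$ in $A$ there is $x$ in $A$ with $x^*ax=1$. Since $A\neq\C$, it is simple and purely infinite, and the same holds for $B$.

By (1), the map $\Phi$ restricts to a homomorphism $A\ts B\ts\GG_0\to A\ts B$, and (\ref{eq-factor}) still holds. All the algebras are now separable. The $KK$-class of $\alpha$ is the external product of the unit of $KK(A\ts B,A\ts B)$ with $[e]\in KK(\C,\GG_0)$, so it is zero. By (\ref{eq-factor}), the unit of $KK(A\ts B,A\ts B)$ is zero.
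\end{proof}

\section{The K\"unneth formula for von Neumann algebras and Roe algebras}

So far it was the injectivity of $\omega_{A,B}$ that failed. In this last section the projection $p$ is used to contradict its surjectivity, even after tensoring with $\Q$.

\subsection{A finite rank condition}

Let $\ev_n:\mathcal B\to\LL(V_n)$ be the $n$-th coordinate. For a $C^*$-algebra $A$ and $y$ in $K_*(A\ts\mathcal B)$, let $y_n$ be the image of $y$ under
$$(\id\ts\ev_n)_*:K_*(A\ts\mathcal B)\longrightarrow K_*(A\ts\LL(V_n))\cong K_*(A).$$
Note that $(\id\ts\ev_n)(p)=p_n$ is a rank one projection of $\LL(V_n)\ts\LL(V_n)$.

\begin{lemma}\label{lem-rank}
If $A$ satisfies the K\"unneth formula, then for every $y$ in $K_*(A\ts\mathcal B)$ the classes $y_n$ span a finite dimensional subspace of $K_*(A)\ts\Q$.
\end{lemma}

\begin{proof}
The cokernel of $\omega_{A,\mathcal B}$ is a torsion group, so $Ny=\sum_{i=1}^kx_i\times z_i$ for some integer $N\geqslant1$. Then $Ny_n=\sum_i(\ev_n)_*(z_i)\,x_i$, where $(\ev_n)_*(z_i)$ lies in $K_*(\LL(V_n))=\Z$.
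\end{proof}

\subsection{Von Neumann algebras}

\begin{theorem}\label{thm-vN}
A von Neumann algebra satisfies the K\"unneth formula if and only if its finite part is a finite direct sum of matrix algebras over commutative von Neumann algebras. In particular, no factor of type $\mathrm{II}_1$ satisfies it.
\end{theorem}

\begin{proof}
Let $N$ be a properly infinite von Neumann algebra, and choose isometries $t_1,t_2,\ldots$ in $N$ with orthogonal ranges. The endomorphism $\sigma(x)=\sum_it_ixt_i^*$ is the orthogonal sum of $\Ad t_1$ and of $\Ad u\circ\sigma$, where $u=\sum_it_{i+1}t_i^*$ and $u^*u=\sigma(1)$. Hence $(\sigma\ts\id)_*=\id+(\sigma\ts\id)_*$ on $K_*(N\ts B)$, and $K_*(N\ts B)=0$ for every $B$. So properly infinite summands play no role, and the condition is sufficient.

Conversely, let $N$ be a finite von Neumann algebra that is not of the stated form. Let $\tau$ be its centre-valued trace, which defines a homomorphism from $K_0(N)$ to the centre. We claim that there are homomorphisms $\rho_n:\LL(V_n)\to N$ with orthogonal ranges such that the elements $\tau(\rho_n(f_n))$ are linearly independent over $\Q$, where $f_n$ is a minimal projection of $\LL(V_n)$. There are two cases.
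\begin{itemize}
\item $N$ has a non-zero summand of type $\mathrm{II}_1$, with unit $z$. Choose positive numbers $c_n$, linearly independent over $\Q$, with $\sum d_nc_n\leqslant1$. This summand contains a family of mutually orthogonal projections, $d_n$ of which have trace $c_nz$ for each $n$. Projections with the same centre-valued trace are equivalent, so they can be completed to systems of matrix units.
\item $N$ has non-zero summands of type $\mathrm I_k$ for infinitely many $k$. Choose distinct such integers $k_n\geqslant d_n$, and embed $\LL(V_n)$ in the summand of type $\mathrm I_{k_n}$. The elements $\tau(\rho_n(f_n))$ are non-zero and have disjoint supports.
\end{itemize}
The strong sum $\rho((a_n)_n)=\sum_n\rho_n(a_n)$ defines a homomorphism $\rho:\mathcal B\to N$. By Lemma \ref{lem-p}, we can form the class $y=[(\rho\ts\id)(p)]$ in $K_0(N\ts\mathcal B)$. Then $y_n=[\rho_n(f_n)]$, and these classes are linearly independent over $\Q$. By Lemma \ref{lem-rank}, $N$ fails the K\"unneth formula.
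\end{proof}

\subsection{Roe algebras}

Let $\Sigma$ be a discrete metric space with bounded geometry. For $d>0$, let $P_d(\Sigma)$ be the Rips complex, whose simplices are the subsets of diameter at most $d$. Let
$$\mu_d:K_*(P_d(\Sigma))\longrightarrow K_*(C^*(\Sigma))$$
be the coarse assembly map, defined on locally finite $K$-homology.

We recall its description from \cite[Chapters 5 and 12]{hr}. A $\Sigma$-module is a separable Hilbert space $\HH=\bigoplus_{x\in\Sigma}\HH_x$. Let $D(\HH)$ be the norm closure of the operators of finite propagation on $\HH$. Let $C^*(\HH)$ be the ideal obtained by closing those with compact matrix entries. Any isometry $\HH\to\ell^2(\Sigma)\ts H$ of propagation zero induces a homomorphism $C^*(\HH)\to C^*(\Sigma)$, whose effect on $K$-theory does not depend on the isometry.

Let $Z$ be a subcomplex of $P_d(\Sigma)$ and let $z$ be in $K_i(Z)$. Truncating a Fredholm module with the barycentric partition of unity, we represent $z$ by
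\begin{itemize}
\item a $\Sigma$-module $\HH$ supported on the vertices of $Z$;
\item a contraction $F$ on $\HH$ of propagation at most $2d$ which, modulo $C^*(\HH)$, is a unitary if $i=0$ and a projection if $i=1$.
\end{itemize}
Then $\mu_d(z)$ is the image of the boundary $\partial[F]$ of $K_i(C^*(\HH))$.

\begin{theorem}\label{thm-Roe}
Let $\Sigma$ be a discrete metric space with bounded geometry. If $C^*(\Sigma)$ satisfies the K\"unneth formula, then the image of $\mu_d$ has finite rank for every $d$.
\end{theorem}

\begin{proof}
Suppose that $\mu_d(K_i(P_d(\Sigma)))$ has infinite rank. Fix $x_0$ in $\Sigma$, and let $Z_n$ be the subcomplex of simplices with no vertex in the ball of centre $x_0$ and radius $n$. Its complement is a finite union of open simplices. By the six-term sequence in $K$-homology, the cokernel of $K_i(Z_n)\to K_i(P_d(\Sigma))$ is finitely generated. We can therefore choose by induction classes $z_n$ in $K_i(Z_n)$ such that the $\mu_d(z_n)$ are linearly independent over $\Q$. Represent $z_n$ by $(\HH_n,F_n)$ as above, and set
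$$\HH=\bigoplus_n\HH_n\ts V_n,\qquad F=\bigoplus_nF_n\ts1.$$

The operator $F$ has propagation at most $2d$. Each point of $\Sigma$ is a vertex of only finitely many $Z_n$, and the $V_n$ are finite dimensional. Hence $F$ is again a unitary (if $i=0$) or a projection (if $i=1$) modulo $C^*(\HH)$.

The algebra $\mathcal B$ acts on $\HH$ by a representation $\rho$ of propagation zero that commutes with $F$. So $p'=(\rho\ts\id)(p)$ is a projection of $D(\HH)\ts\mathcal B$ that commutes with $F\ts1$. Modulo the ideal $C^*(\HH)\ts\mathcal B$, the element $p'(F\ts1)+1-p'$ is a unitary if $i=0$, and $p'(F\ts1)$ is a projection if $i=1$. Let $y$ be the image in $K_i(C^*(\Sigma)\ts\mathcal B)$ of the boundary of this class.

The map $\id\ts\ev_n$ sends $p'$ to $1_{\HH_n}\ts p_n$, and $p_n$ has rank one. By naturality of the boundary map, $y_n=\mu_d(z_n)$. This contradicts Lemma \ref{lem-rank}.
\end{proof}

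\begin{corollary}
The Roe algebra of a non-abelian finitely generated free group does not satisfy the K\"unneth formula.
\end{corollary}

\begin{proof}
The complex $P_1(\Sigma)$ is the Cayley tree $T$. The group
$$K_1(T)\cong\operatorname{Hom}(C(\partial T,\Z)/\Z,\Z)$$
has infinite rank. The tree is uniformly contractible and has finite asymptotic dimension, so $\mu_1$ is an isomorphism by \cite{yu}. Theorem \ref{thm-Roe} applies.
\end{proof}

\begin{remark}
Oyono-Oyono and Yu \cite{oy} prove the K\"unneth formula for the uniform Roe algebra of a space with bounded geometry and finite asymptotic dimension. They also show that the Roe algebra of such a space decomposes into uniform products of simpler algebras, which they call a $\pi$-decomposition. The corollary shows that their theorem does not extend to Roe algebras, already in asymptotic dimension one. In particular, a $\pi$-decomposition does not by itself imply the K\"unneth formula.
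\end{remark}

\end{document}
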